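\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
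\DeclareMathOperator{\IPD}{IPD}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\Cyc}{Cyc}

\begin{document}
\title{The Dao--Kurano Conjecture beyond Isolated Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp vanishing theorem for Hochster's theta pairing over an arbitrary local hypersurface, and for Dao's eta pairing over an arbitrary local complete intersection. For isolated hypersurface singularities it specializes to a conjecture of Dao--Kurano. The proof compares Adams operations on matrix factorizations with those on \'etale $K$-theory.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(A,\m)$ be a local hypersurface of Krull dimension $d$; that is, $A$ is a Noetherian local ring whose completion is $Q/(f)$, with $Q$ regular local and $f\ne0$. For a finitely generated $A$-module $M$, let $\IPD(M)$ be the closed subset of $\Spec(A)$ consisting of $\m$ and the primes at which $M$ has infinite projective dimension. If $A$ has an isolated singularity, then $\IPD(M)=\{\m\}$ for every $M$. The modules $\Tor_i^A(M,N)$ are $2$-periodic for $i\gg0$, and they have finite length for $i\gg0$ exactly when $\IPD(M)\cap\IPD(N)=\{\m\}$ (\cite{HW} Theorem 1.9).

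\begin{defn}[Hochster, \cite{Ho}]
If $\IPD(M)\cap\IPD(N)=\{\m\}$, set
$$\theta(M,N)=\len\Tor^A_{2i}(M,N)-\len\Tor^A_{2i+1}(M,N),\qquad i\gg0.$$
\end{defn}

\begin{conj}[Dao--Kurano, \cite{DK} Conjecture 3.1 (3)]\label{conj}
If $A$ has an isolated singularity and $\dim(M)\le\frac d2$, then $\theta(M,N)=0$ for all finitely generated $N$.
\end{conj}

Earlier work establishes Conjecture~\ref{conj} in these cases:
\begin{itemize}
\item $A$ is the local ring at the vertex of a cone over a smooth projective variety, or $A$ is an excellent $\Q$-algebra and $d\le6$ (Dao--Kurano, \cite{DK}).
\item $A$ is a local ring of a complex affine hypersurface (Brown, \cite{Br}). Brown--Walker later showed that, for complex isolated singularities, $\theta$ vanishes outside the middle Adams weight (\cite{BW} Section 8).
\item $d$ is even, and $f$ has an isolated critical point on a complex manifold (Buchweitz--van Straten, \cite{BvS}; see also \cite{PV}) or on a smooth variety over a perfect field (Walker, \cite{Wa17}, who treats further cases). Here $\theta$ vanishes identically.
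\end{itemize}
In addition, Brown--Miller--Thompson--Walker show in every characteristic that $\theta(M,N)=0$ when $Q/(f)$ has an isolated singularity and $\dim(M)+\dim(N)\le d$ (\cite{BMTW}).

We remove both the restrictions on the base and the assumption that the singularity is isolated.

\begin{thm}\label{main}
Let $A$ be any local hypersurface of dimension $d$. Let $M$ and $N$ be finitely generated $A$-modules with $\Supp(M)\cap\IPD(N)\subseteq\{\m\}$ and $\dim\IPD(N)\le t$. If
$$\dim(M)\le\frac{d-t}{2},$$
then $\theta(M,N)=0$.
\end{thm}

The ring $Q$ may be ramified, and $A$ need not be reduced or excellent. The case $t=0$ contains Conjecture~\ref{conj}.

Theorem~\ref{main} is part of a result on complete intersections. Suppose $\widehat A=Q/(f_1,\dots,f_c)$ for a regular sequence of length $c\ge1$ in a regular local ring, and define $\IPD$ as before. If $\Tor_i^A(M,N)$ has finite length for $i\ge i_0$, Dao \cite{Da} defines
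$$\eta_c(M,N)=\lim_{h\to\infty}\frac1{h^c}\sum_{i=i_0}^h(-1)^i\len\Tor_i^A(M,N).$$
Thus $\eta_1=\theta/2$.

\begin{thm}\label{ci}
Let $A$ be such a complete intersection, of dimension $d$. Let $M$ and $N$ be finitely generated $A$-modules with $\IPD(M)\cap\IPD(N)=\{\m\}$, $\dim\IPD(M)\le s$, and $\dim\IPD(N)\le t$. Then $\eta_c(M,N)=0$ in each of the following cases:
\begin{enumerate}
\item $\Supp(M)\cap\IPD(N)\subseteq\{\m\}$ and $\dim(M)\le\frac{d-t}{2}+c-1$;
\item $\lceil\frac{d+s}{2}\rceil+\lceil\frac{d+t}{2}\rceil<d+c$;
\item $\Supp(M)\cap\IPD(N)$ and $\IPD(M)\cap\Supp(N)$ lie in $\{\m\}$, and $\dim(M)+\dim(N)<d+c$.
\end{enumerate}
\end{thm}

All three inequalities are sharp, for every $c$ (Section~\ref{sharp}).

\begin{rem}
Part (3) extends the theorem of \cite{BMTW}. The inequality in (2) holds whenever $s+t\le2c-3$. For $s=t=0$ it holds if $d$ is even or $c\ge2$. The vanishing of $\eta_c$ for isolated singularities with $c\ge2$ was proved in the graded case in \cite{MPSW}, and for quotients of smooth algebras in characteristic $0$ in \cite{Wa16}.
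\end{rem}

One may ask whether the hypothesis on $\Supp(M)$ in Theorem~\ref{main} can be weakened to the requirement that $\theta(M,N)$ be defined. It cannot, even when $\dim(M)=1$ (Proposition~\ref{curve}). In equal characteristic we determine exactly how large the singular locus may be if Conjecture~\ref{conj} is to hold with no hypothesis on supports.

\begin{thm}\label{verbatim}
For integers $d\ge2$ and $\sigma\ge0$, the following are equivalent:
\begin{enumerate}
\item[(a)] Over every complete local hypersurface of dimension $d$ that contains a field and has singular locus of dimension at most $\sigma$, one has $\theta(M,N)=0$ whenever $\theta(M,N)$ is defined and $\dim(M)\le\frac d2$.
\item[(b)] Either $\sigma=0$, or $\sigma=1$ and $d$ is odd.
\end{enumerate}
When \textup{(b)} fails, there is a counterexample to \textup{(a)} with $\dim(M)=1$.
\end{thm}

The field is needed only for the case $\sigma=1$, $d$ odd. We do not settle that case in mixed characteristic.

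We follow Brown's strategy \cite{Br} of comparing Adams weights with a bound on cohomology, and we use the Adams operations on matrix factorizations from \cite{BMTW}. \'Etale $K$-theory was first applied to $\theta$ by Walker \cite{Wa17}, following the topological argument of \cite{BvS}. The arguments of \cite{Br}, \cite{BvS} and \cite{Wa17} rest on a Milnor fiber. We use instead the hypersurface $f+uv=0$ of Kn\"orrer periodicity \cite{Kn}, which exists for every $Q$ and $f$. A module $N$ gives a vector bundle on the complement of $\IPD(N)$ in this hypersurface, and we show that $\theta(-,N)$ depends only on the class of that bundle in \'etale $K$-theory. Gabber's purity theorems then bound the weights of the class.

Sections~\ref{etale} and~\ref{mfs} recall the two kinds of Adams operations, and Section~\ref{compat} relates them. Theorems~\ref{main} and~\ref{ci} are proved in Section~\ref{proofs}. Section~\ref{sharp} contains the examples, and Section~\ref{last} proves Theorem~\ref{verbatim}.

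\section{Adams operations on \'etale $K$-theory}\label{etale}

Fix distinct primes $\ell,p\ge5$. The results of this section are standard, or follow quickly from the theorems cited.

\subsection{Weights}
We consider quasi-affine Noetherian $\Z[1/\ell]$-schemes $X$ of finite dimension whose residue fields have bounded $\ell$-cohomological dimension. The last condition holds for schemes of finite type over a prime field. By a theorem of Gabber (\cite{ILO} Expos\'e XVIII$_{\mathrm A}$), it also holds for subschemes and localizations of the spectrum of a strictly henselian Noetherian local ring.

Let $L$ denote $K(1)$-localization of spectra at $\ell$. It preserves fiber sequences, and it does not distinguish connective from non-connective $K$-theory. For $Z\subseteq X$ closed, set
$$\cK^Z(X)=\pi_0\operatorname{fib}\bigl(LK(X)\to LK(X\setminus Z)\bigr)\otimes\Q,\qquad \cK(X)=\cK^X(X).$$
There is an exact sequence $\cK^Z(X)\to\cK(X)\to\cK(X\setminus Z)$. There is also a natural map $K_0^Z(X)\to\cK^Z(X)$ from the Grothendieck group of perfect complexes supported on $Z$. We use two facts.

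\begin{itemize}
\item Thomason's descent theorem (\cite{Th}; in this generality, \cite{CM} Theorem 1.3) gives a natural convergent spectral sequence, with finitely many nonzero columns,
$$H^a_Z(X,\Z_\ell(j))\Longrightarrow\pi_{2j-a}\operatorname{fib}\bigl(LK(X)\to LK(X\setminus Z)\bigr).$$
The left side is continuous \'etale cohomology. For a separably closed field $k$, the map $K_0(k)\to\pi_0LK(k)$ is the inclusion $\Z\subset\Z_\ell$.
\item The presheaf $LK$ has an Adams operation $\psi=\psi^p$. It is compatible with the usual operation on $K_0(X)$, and it acts on the coefficients $\Z_\ell(j)$ by $p^j$. Indeed, $\psi^p$ acts on the motivic spectrum $\mathrm{KGL}[1/p]$ over $\Z$ (\cite{Ri} Section 5.3), hence on $KH[1/p]$ (\cite{Ci}), and $LK=L(KH[1/p])$ on $\Z[1/\ell]$-schemes (\cite{TT} Section 9). Compatibility on $K_0(X)$ reduces to Grassmannians, since vector bundles on $X$ are globally generated.
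\end{itemize}

Thus $\cK^Z(X)$ has a finite filtration on whose graded pieces $\psi$ acts by distinct powers of $p$. We obtain a natural finite decomposition
$$\cK^Z(X)=\bigoplus_{j\ge0}\cK^Z(X)^{(j)}.$$
Here $\cK^Z(X)^{(j)}$ is the $p^j$-eigenspace of $\psi$, and it is a subquotient of $H^{2j}_Z(X,\Z_\ell(j))\otimes\Q$. In particular, it vanishes if $H^a_Z(X,\Z/\ell^r(j))=0$ for $a=2j-1,2j$ and all $r$.

We say that a class \emph{has weights $\ge e$} if its components with $j<e$ vanish. For a class in $K_0(X)$, this refers to its image in $\cK(X)$. The component of weight $0$ is detected at geometric points, so it vanishes for a class of rank zero.

\subsection{Lower bounds on weights}

\begin{thm}[Gabber; see \cite{Fu}, and \cite{CS} Theorem 1.1.1 and Section 3.1]\label{gabber}
Let $(B,\mathfrak n)$ be a strictly henselian Noetherian local ring in which $\ell$ is invertible. Then $H^a_{\mathfrak n}(\Spec B,\Z/\ell^r)=0$ for $a<\dim B$ if $B$ is a complete intersection, and for $a<2\dim B$ if $B$ is regular.
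\end{thm}

Suppose $\dim\cO_{X,z}\ge q$ for all $z\in Z$. It follows that
\begin{equation}\label{depth}
H^a_Z(X,\Z/\ell^r(j))=0\quad\text{for}\quad
\begin{cases}a<q&\text{if $X$ is locally a complete intersection,}\\ a<2q&\text{if $X$ is regular.}\end{cases}
\end{equation}
To see this, take the least $a$ for which the $a$-th local cohomology sheaf along $Z$ is nonzero. Let $z$ be a generic point of the support of a nonzero local section. That section gives a nonzero element of $H^a_z(\Spec\cO^{\mathrm{sh}}_{X,z},\Z/\ell^r)$, and Theorem~\ref{gabber} bounds $a$.

\begin{prop}\label{weights}\leavevmode
\begin{enumerate}
\item If $X$ is regular and $\dim\cO_{X,z}\ge q$ for all $z\in Z$, then every class in $\cK^Z(X)$ has weights $\ge q$.
\item Let $R$ be a strictly henselian local complete intersection of dimension $d$ in which $\ell$ is invertible. Let $Z\subseteq\Spec(R)$ be closed of dimension $t\ge0$, with complement $U$. For each $\nu\in K_0(U)$ there is an integer $\rho$ such that $\nu-\rho[\cO_U]$ has weights $\ge\lfloor\frac{d-t}2\rfloor$.
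\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is immediate from \eqref{depth}. In (2) we may assume $d-t\ge2$. Apply \eqref{depth} with $q=d-t$. Since $\Spec(R)$ has no higher \'etale cohomology, $U$ is connected and $H^a(U,\Z/\ell^r)=0$ for $0<a<d-t-1$. Hence $\cK(U)^{(j)}=0$ for $0<j<\lfloor\frac{d-t}2\rfloor$. Take $\rho$ to be the rank of $\nu$.
\end{proof}

\section{Adams operations on matrix factorizations}\label{mfs}

In this section and the next, $(Q,\m,k)$ is a strictly henselian regular local ring of dimension $n$ in which $\ell$ and $p$ are invertible. In particular, $Q$ contains the $p$-th roots of unity.

A \emph{matrix factorization} $E=(\partial_1,\partial_0)$ of $f\in Q$ consists of maps $\partial_1\colon E_1\to E_0$ and $\partial_0\colon E_0\to E_1$ of finite free modules whose composites are multiplication by $f$. Let $\mf^Z(Q,f)$ be the category of those that are contractible at each prime outside the closed set $Z$. Its Grothendieck group is formed using short exact sequences and homotopy equivalences. Tensor product takes $\mf^Y(Q,f)\times\mf^Z(Q,g)$ to $\mf^{Y\cap Z}(Q,f+g)$. For a $\Z/2$-graded complex $C$ with finite length homology, put $\chi(C)=\len H_0(C)-\len H_1(C)$.

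The cyclic group $C_p$ acts on $E^{\otimes p}$, which is a factorization of $pf$. Divide its map $\partial_0$ by $p$ to get a factorization of $f$, and set
$$\psi[E]=\sum_{\zeta^p=1}\zeta\,[(E^{\otimes p})^{(\zeta)}].$$
The superscript denotes an eigenspace of a fixed generator, and the coefficients are read in $\Z[e^{2\pi i/p}]$. The eigenspaces with $\zeta\ne1$ are isomorphic, so this is an integral class.

\begin{thm}[\cite{BMTW} Theorem 2.10 and Section 3]\label{bmtw}
The formula defines an endomorphism $\psi$ of $K_0(\mf^Z(Q,f))$. It commutes with tensor products, with extension of scalars, and with enlarging $Z$. Moreover:
\begin{enumerate}
\item $\psi[(g,h)]=p[(g,h)]$ in $K_0(\mf^{V(g,h)}(Q,gh))$ for $g,h\in Q$;
\item $\chi\circ\psi=p^n\chi$ on $K_0(\mf^{\m}(Q,0))$.
\end{enumerate}
\end{thm}

Now fix $0\ne f\in\m$. The letters $Y,Z$ will denote nonempty closed subsets of $\Spec Q/(f)$, and we write $\coker E$ for $\coker\partial_1$. If $N$ is a finitely generated $Q/(f)$-module with $\IPD(N)\subseteq Z$, then a high even syzygy of $N$ is $\coker E$ for some $E\in\mf^Z(Q,f)$ (\cite{Ei}). Choose such an $E$ and put $[N]_Z=[E]$.

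Let $E^\circ=(\partial_1,-\partial_0)$, a factorization of $-f$. When $Y\cap Z=\{\m\}$, define
$$\langle-,-\rangle\colon K_0(\mf^Y(Q,f))_\Q\times K_0(\mf^Z(Q,f))_\Q\to\Q,\qquad\langle[F],[E]\rangle=\chi(F\otimes E^\circ).$$
The surjection $E^\circ\to\coker E$ has contractible kernel. Hence
\begin{equation}\label{theta}
\langle[F],[E]\rangle=\chi(F\otimes\coker E)=\theta(\coker F,\coker E).
\end{equation}
So the pairing is symmetric, and $\langle[M]_Y,[N]_Z\rangle=\theta(M,N)$.

Multiplication by $(-1)^{\lfloor i/2\rfloor}$ on tensors with $i$ odd factors is an equivariant isomorphism $(E^\circ)^{\otimes p}\cong(E^{\otimes p})^\circ$. Theorem~\ref{bmtw} therefore gives
\begin{equation}\label{scale}
\langle\psi\alpha,\psi\beta\rangle=p^n\langle\alpha,\beta\rangle.
\end{equation}

\section{Compatibility of Adams operations}\label{compat}

\subsection{The hypersurface $f+uv$}
Let $\widetilde Q$ be the henselization of $Q[u,v]$ at $(\m,u,v)$, and set
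$$S=\widetilde Q/(f+uv),\qquad X=\Spec(S).$$
Then $\dim X=n+1$, and $X$ is regular wherever $u$ or $v$ is invertible. We identify $\Spec Q/(f)$ with $V(u,v)\subseteq X$, so that $Y$ and $Z$ are closed subsets of $X$.

For a $Q/(f)$-module $N$, let $N[v]$ denote the $S$-module $N\otimes_Q\widetilde Q/(u)$. This is an exact functor of $N$. It sends $Q/(f)$ to $S/(u)$, and $u$ is a non-zero-divisor on $S$.

For $E\in\mf^Z(Q,f)$, put $\widetilde E=E\otimes_Q(u,v)\in\mf^Z(\widetilde Q,f+uv)$. Its map from odd to even degree is
$$\begin{pmatrix}\partial_1&u\\-v&\partial_0\end{pmatrix}.$$
If $E_0$ has rank $r$, projection to the first summand gives an exact sequence
\begin{equation}\label{knorrer}
0\to S^r\to\coker\widetilde E\to(\coker E)[v]\to0.
\end{equation}
Only exactness on the left needs comment. Suppose the matrix sends $(a,b)$ to $(0,y)$. Since $\partial_1$ is injective modulo $u$, we have $a=ua'$ and $b=-\partial_1a'$ for some $a'$. Thus $y=-(f+uv)a'$.

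The module $\coker\widetilde E$ is locally free on $X\setminus Z$. So $(\coker E)[v]$ has finite projective dimension there, and we may define
$$\kappa_Z\colon K_0(\mf^Z(Q,f))\to K_0(X\setminus Z),\qquad [E]\mapsto[(\coker E)[v]]=[\coker\widetilde E]-r[\cO].$$
This is well defined because $\coker$ is exact, homotopy equivalent factorizations have the same cokernel up to free summands, and $[S/(u)]=0$. The last equality also shows that $\kappa_Z([N]_Z)=[N[v]]$ for every $N$ with $\IPD(N)\subseteq Z$. Let
$$\gamma_Z\colon K_0(\mf^Z(Q,f))_\Q\to\cK(X\setminus Z)$$
be the map induced by $\kappa_Z$.

\subsection{Compatibility}

\begin{prop}\label{compatible}
We have $\kappa_Z\psi=\psi\kappa_Z$ after tensoring with $\Q$. In particular, $\gamma_Z\psi=\psi\gamma_Z$.
\end{prop}

\begin{proof}
For a $\Z/2$-graded vector bundle $V$ on $X\setminus Z$ with an action of $C_p$, put
$$\phi(V)=\sum_\zeta\zeta\bigl([V_0^{(\zeta)}]-[V_1^{(\zeta)}]\bigr).$$
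The function $\phi$ is additive and multiplicative. For a $\Z/2$-graded bundle $B$ it satisfies Atiyah's formula
$$\phi(B^{\otimes p})=\psi([B_0]-[B_1])$$
(cf.\ \cite{At}). Indeed, by the splitting principle we may assume that $B$ is a sum of line bundles. The mixed terms of $B^{\otimes p}$ are then permuted freely and contribute zero.

An object $G$ of $\mf^Z(\widetilde Q,f+uv)$ restricts to a locally contractible $\Z/2$-graded complex $\overline G$ on $X\setminus Z$. Let $B=\Cyc(\overline G)$ be its bundle of cycles, and put $z(G)=[B_0]-[B_1]$. Modulo $\Z[\cO]$ we have $z(G)=-2[\coker G]$, so $z$ defines a homomorphism to $K_0(X\setminus Z)/\Z[\cO]$. We claim that
\begin{equation}\label{z}
z(\psi[G])=p\,\psi(z(G)).
\end{equation}

The filtration $B\subset\overline G$ has associated graded complex $\Lambda(\epsilon)\otimes B$, where $\epsilon$ is odd and the differential is $\partial/\partial\epsilon$. Locally, a choice of complement to $B$ identifies $\overline G$ with this complex. Therefore $\Cyc(\overline G^{\otimes p})$ has an equivariant filtration by subbundles with associated graded
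$$\Cyc\bigl(\Lambda(\epsilon_1,\dots,\epsilon_p)\otimes B^{\otimes p}\bigr)=\Lambda(T)\otimes B^{\otimes p},$$
where $T$ is spanned by the differences $\epsilon_i-\epsilon_j$. Each nontrivial character of $C_p$ occurs once in $T$, so $\phi(\Lambda(T))=\prod_{\zeta\ne1}(1-\zeta)=p$. Dividing a differential by $p$ does not change the cycles, and \eqref{z} follows.

Let $\beta\in K_0(\mf^Z(Q,f))$ and $\widetilde\beta=\beta\otimes[(u,v)]$. By Theorem~\ref{bmtw}, $\psi\widetilde\beta=p\,\widetilde{\psi\beta}$. Also $z(\widetilde\beta)=-2\kappa_Z(\beta)$. So \eqref{z} gives $\kappa_Z\psi\beta=\psi\kappa_Z\beta$ modulo $\Q[\cO]$. Both sides have rank zero, so they are equal.
\end{proof}

\subsection{The theta pairing factors through \'etale $K$-theory}
Let $\cP$ be the exact category of $\Z/2$-graded complexes of finitely generated $S$-modules with finite length homology. Write $C_i$, $B_i$ and $H_i$ for the functors of terms, boundaries and homology. The next lemma is a spectrum-level form of Sherman's mirror image sequences; compare \cite{Wa17} Section 3.

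\begin{lem}\label{index}
There is a map of spectra $\iota\colon K(\cP)\to K(k)$ that induces $\chi$ on $\pi_0$ and is null-homotopic on the subcategory of acyclic complexes.
\end{lem}

\begin{proof}
Let $q$ denote restriction to $X\setminus\{\m\}$. Localization and d\'evissage \cite{Qu} give a fiber sequence
$$K(k)\to G(X)\xrightarrow{q}G(X\setminus\{\m\}).$$
Objects of $\cP$ become acyclic after applying $q$. So the functors $qB_i$ are exact on $\cP$, and there are natural exact sequences $0\to qB_i\to qC_i\to qB_{i+1}\to0$. The additivity theorem gives homotopies
$$K(qC_0)\simeq K(qB_0)+K(qB_1)\simeq K(qC_1).$$
The resulting null-homotopy of $q\circ(K(C_0)-K(C_1))$ lifts $K(C_0)-K(C_1)$ to a map $\iota\colon K(\cP)\to K(k)$.

Let $\Phi\colon\cE\to\cP$ be an exact functor such that the $B_i\Phi$ and $H_i\Phi$ are exact. Now additivity applies before restriction, to the filtration of $C_i\Phi$ with quotients $B_i\Phi$, $H_i\Phi$, $B_{i+1}\Phi$. It gives a homotopy
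$$K(C_0\Phi)-K(C_1\Phi)\simeq K(H_0\Phi)-K(H_1\Phi)$$
of maps to $G(X)$. By naturality of the additivity homotopies, its image under $q$ is the null-homotopy chosen above. Hence $\iota\circ K(\Phi)\simeq K(H_0\Phi)-K(H_1\Phi)$ as maps to $K(k)$.

Taking $\cE$ to be $\cP$ with the split exact structure proves the first assertion. Taking $\cE$ to be the category of acyclic complexes proves the second.
\end{proof}

\begin{prop}\label{factor}
Suppose $Y\cap Z=\{\m\}$, $\alpha\in K_0(\mf^Y(Q,f))_\Q$, and $\beta\in K_0(\mf^Z(Q,f))_\Q$. If $\gamma_Y(\alpha)=0$ or $\gamma_Z(\beta)=0$, then $\langle\alpha,\beta\rangle=0$.
\end{prop}

\begin{proof}
By symmetry we may assume $\gamma_Z(\beta)=0$. We may also assume $\alpha=[F]$ and $\beta=\sum n_i[E^i]$ with $n_i\in\Z$.

Let $\cH$ be the exact category of finitely generated $S$-modules that have finite projective dimension on $X\setminus Z$. For $V\in\cH$, put $\Phi(V)=\widetilde F\otimes_{\widetilde Q}V$. This complex is locally contractible off $Y$. It is acyclic off $Z$, because $\widetilde F\otimes S$ is an acyclic complex of free $S$-modules. So $\Phi$ is an exact functor $\cH\to\cP$.

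For $N=\coker E^i$, reduction modulo $v$ maps $(u,v)\otimes N[v]$ onto $N$, placed in odd degree, with contractible kernel. By \eqref{theta}, the class $b=\sum n_i[(\coker E^i)[v]]\in K_0(\cH)$ satisfies
\begin{equation}\label{chiPhi}
\chi(\Phi(b))=-\langle\alpha,\beta\rangle.
\end{equation}

Truncating free resolutions identifies $D^b(\cH)$ with the category of objects of $D^b(\operatorname{mod}S)$ that are perfect on $X\setminus Z$. Its quotient by the objects supported on $Z$ is the category of perfect complexes on $X\setminus Z$. Waldhausen localization (\cite{TT} Section 1) and d\'evissage give a fiber sequence
\begin{equation}\label{loc}
LG(Z)\to LK(\cH)\to LK(X\setminus Z),
\end{equation}
where $Z$ has its reduced structure.

We claim that $\iota\circ K(\Phi)$ is null-homotopic on $G(Z)$. A coherent sheaf $V$ on $Z$ is killed by $u$, $v$ and $f$. So $\Phi(V)\cong C\oplus C[1]$ naturally, where $C=F\otimes_QV\in\cP$. Apply additivity to
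$$0\to C\to\operatorname{cone}(\mathrm{id}_C)\to C[1]\to0.$$
On $G(Z)$, the functor $\Phi$ thus induces the same map as a functor with acyclic values. Lemma~\ref{index} proves the claim.

The image of $b$ in $K_0(X\setminus Z)$ is $\kappa_Z(\beta)$, and $\gamma_Z(\beta)=0$. By \eqref{loc}, a nonzero multiple of the image of $b$ in $\pi_0LK(\cH)$ comes from $\pi_0LG(Z)$. Applying $L(\iota\circ K(\Phi))$, we find that the integer $\chi(\Phi(b))$ is torsion in $\pi_0LK(k)=\Z_\ell$. It is therefore zero, and \eqref{chiPhi} finishes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{ci}}\label{proofs}

Keep the notation of Section~\ref{compat}. Let $f=f_1,\dots,f_c$ be a regular sequence in $\m$, and let $R=Q/(f_1,\dots,f_c)$, of dimension $d=n-c$. For an $R$-module, $\IPD$ is taken over $R$. It contains the corresponding locus over $Q/(f)$, since $R$ has finite projective dimension over $Q/(f)$.

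\begin{prop}\label{bound}
Let $N$ be a finitely generated $R$-module, and let $Z\subseteq\Spec(R)$ be a closed set of dimension $t$ containing $\IPD(N)$. Then $\gamma_Z([N]_Z)$ has weights $\ge\lfloor\frac{d-t}2\rfloor+c$. If $\Supp(N)\subseteq Z$, it has weights $\ge n-t$.
\end{prop}

\begin{proof}
Let $X'=\Spec R[v]$, in the notation of Section~\ref{compat}. This is the closed subscheme of $X$ defined by the regular sequence $u,f_2,\dots,f_c$. Let $\pi\colon X'\to\Spec(R)$ be the flat projection, and set $Z'=\pi^{-1}(Z)$.

The set $Z'$ has dimension $t+1$, and $Z'\cap V(v)=Z$. So $Z'\setminus Z$ lies in the regular open set $v\ne0$, and its points have codimension at least $n-t$. By excision and Proposition~\ref{weights}(1), the restriction
\begin{equation}\label{inj}
\cK(X\setminus Z)^{(j)}\to\cK(X\setminus Z')^{(j)}\quad\text{is injective for }j<n-t.
\end{equation}
If $\Supp(N)\subseteq Z$, then $N[v]$ vanishes on $X\setminus Z'$. This proves the second assertion.

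For the first, put $e=\lfloor\frac{d-t}2\rfloor$ and $U=\Spec(R)\setminus Z$. By Proposition~\ref{weights}(2), some class $\nu=[N]-\rho[\cO_U]\in K_0(U)$ has weights $\ge e$. So for large $J$, the polynomial $P(x)=\prod_{j=e}^J(x-p^j)$ has the property that $P(\psi)\nu$ maps to zero in $\cK(U)$.

Let $i\colon X'\setminus Z'\to X\setminus Z'$ be the inclusion. The Koszul complex shows that $i_*[\cO]=0$, so
$$i_*\pi^*\nu=[N[v]]\quad\text{in }K_0(X\setminus Z').$$
The conormal bundle of $i$ is trivial of rank $c$. The Adams--Riemann--Roch theorem for regular embeddings (\cite{FL} Chapter V, Theorem 6.3) therefore gives $\psi i_*=p^ci_*\psi$ on $K_0$. Hence
$$P(p^{-c}\psi)[N[v]]=i_*\pi^*P(\psi)\nu.$$
The map $i_*\pi^*$ comes from an exact functor on perfect complexes, so it extends to a map $\cK(U)\to\cK(X\setminus Z')$. The right side thus vanishes in $\cK(X\setminus Z')$. This means that $[N[v]]$ has weights $\ge e+c$ on $X\setminus Z'$. Since $e+c\le n-t$, the result follows from \eqref{inj}.
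\end{proof}

We include a proof of the following change of rings formula of Dao.

\begin{lem}[\cite{Da} Theorem 4.3]\label{change}
If $\IPD(M)\cap\IPD(N)=\{\m\}$, then $2^cc!\,\eta_c^R(M,N)=\theta^{Q/(f)}(M,N)$.
\end{lem}

\begin{proof}
Write $\theta$ for the right side, and let $b_i=\len\Tor_i^R(M,N)$ for $i\gg0$. It suffices to show that
$$b_i=O(i^{c-1}),\qquad b_{2i}-b_{2i+1}=\theta\,\frac{i^{c-1}}{(c-1)!}+O(i^{c-2}).$$
This is clear for $c=1$. For $c\ge2$, define $b_i'$ in the same way over $R'=Q/(f_1,\dots,f_{c-1})$. There is a long exact sequence
$$\cdots\to\Tor_i^{R'}(M,N)\to\Tor_i^R(M,N)\to\Tor_{i-2}^R(M,N)\to\Tor_{i-1}^{R'}(M,N)\to\cdots.$$
It gives $b_i\le b_{i-2}+b_i'$ and, on taking alternating sums from a fixed large $j_0$,
$$b_{2i}-b_{2i+1}=\sum_{j=j_0}^i(b'_{2j}-b'_{2j+1})+O(1+b'_{2i+1}).$$
Both estimates follow by induction on $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ci}]
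We may assume $M,N\ne0$. Let $R$ be the strict henselization of $\widehat A$. The map $A\to R$ is faithfully flat, and $\m R$ is maximal. So extension of scalars preserves lengths, and it replaces $\Supp$ and $\IPD$ by their preimages, which have the same dimensions. We may therefore assume that $A=R$ is as above, with $\ell$ and $p$ chosen different from the residue characteristic.

Let $Y=\IPD(M)$ and $Z=\IPD(N)$. We may assume $s=\dim Y$ and $t=\dim Z$. Put $\alpha=[M]_Y$ and $\beta=[N]_Z$. By Lemma~\ref{change} and \eqref{theta}, we must show that $\langle\alpha,\beta\rangle=0$.

Choose $J$ bounding the weights on the complements in $X$ of $Y$, $Z$, $\Supp(M)$ and $\Supp(N)$. Let $e_0,\dots,e_J\in\Q[x]$ be the Lagrange interpolation polynomials for $p^0,\dots,p^J$. Put $\alpha_j=e_j(\psi)\alpha$ and $\beta_j=e_j(\psi)\beta$, so that $\alpha=\sum\alpha_j$ and $\beta=\sum\beta_j$. By Proposition~\ref{compatible}, $\gamma_Y(\alpha_j)$ is the weight $j$ component of $\gamma_Y(\alpha)$, and $\gamma_Y(\psi\alpha_j-p^j\alpha_j)=0$. The same holds for $\beta$. Equation \eqref{scale} and Proposition~\ref{factor} give
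$$p^n\langle\alpha_i,\beta_j\rangle=\langle\psi\alpha_i,\psi\beta_j\rangle=p^{i+j}\langle\alpha_i,\beta_j\rangle.$$
Consequently
\begin{equation}\label{sum}
\langle\alpha,\beta\rangle=\sum_{i+j=n}\langle\alpha_i,\beta_j\rangle.
\end{equation}

Suppose that a term $\langle\alpha_i,\beta_j\rangle$ of this sum is nonzero. By Propositions~\ref{factor} and~\ref{bound},
\begin{equation}\label{ij}
i\ge\Bigl\lfloor\frac{d-s}2\Bigr\rfloor+c,\qquad j\ge\Bigl\lfloor\frac{d-t}2\Bigr\rfloor+c.
\end{equation}
Since $i+j=d+c$, these inequalities say that $j\le\lceil\frac{d+s}2\rceil$ and $i\le\lceil\frac{d+t}2\rceil$. This is impossible in case (2).

Now assume that $W=\Supp(M)$ meets $Z$ only in $\m$. Then $\langle\alpha_i,\beta_j\rangle$ may be computed with $W$ in place of $Y$. By Proposition~\ref{factor}, the weight $i$ component of $\gamma_W([M]_W)$ is nonzero. The second assertion of Proposition~\ref{bound} gives $i\ge n-\dim(M)$, that is,
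$$j\le\dim(M).$$
In case (1) this contradicts \eqref{ij}. In case (3) we also have $i\le\dim(N)$ by symmetry, which contradicts $i+j=d+c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
This is Theorem~\ref{ci}(1) with $c=1$.
\end{proof}

\section{Sharpness}\label{sharp}

Let $k$ be an algebraically closed field of any characteristic. We use Hochster's formula \cite{Ho}: if $M\otimes N$ has finite length, then $\theta^{Q/(f)}(M,N)=\sum_i(-1)^i\len\Tor_i^Q(M,N)$.

\subsection{The inequalities}

\begin{prop}\label{planes}
Let $a,b\ge c\ge1$ and $d=a+b-c$. There is a complete intersection of dimension $d$ and codimension $c$, with modules $M$ and $N$ of dimensions $a$ and $b$, such that $M\otimes N=k$, $\eta_c(M,N)\ne0$, and
$$\dim\IPD(M)\le\max(0,2a-d-1),\qquad\dim\IPD(N)\le\max(0,2b-d-1).$$
\end{prop}

\begin{proof}
Let $Q=k[[x_1,\dots,x_b,y_1,\dots,y_a]]$, and let $f_1,\dots,f_c$ be general bilinear forms in $x$ and $y$. They form a regular sequence, since the ideal $(x)(y)$ has height at least $c$. Put $R=Q/(f_1,\dots,f_c)$, $M=Q/(x)$ and $N=Q/(y)$. Lemma~\ref{change} and Hochster's formula give $2^cc!\,\eta_c(M,N)=1$.

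The set $\IPD(N)$ consists of singular points of $\Spec(R)$ lying on $V(y)$. At such a point, the $c\times a$ matrix $(\partial f_i/\partial y_j)$ has rank less than $c$. For a fixed $x\ne0$ in $k^b$, this matrix is a surjective linear function of the coefficients of the $f_i$. Matrices of rank less than $c$ have codimension $a-c+1$. A dimension count on the incidence variety now shows that, for general $f_i$, the degeneracy locus is a cone of dimension at most $\max(0,b-a+c-1)$. Since $b-a+c-1=2b-d-1$, this is the bound for $N$. The bound for $M$ is symmetric.
\end{proof}

Fix $c\ge1$ and $0\le s,t\le d$. The proposition shows that no inequality in Theorem~\ref{ci} can be relaxed:
\begin{itemize}
\item The least dimension not covered by (1) is $a=\lfloor\frac{d-t}2\rfloor+c$. If $a\le d$, take $b=d+c-a=\lceil\frac{d+t}2\rceil$. Then $\dim\IPD(N)\le t$ and $\eta_c(M,N)\ne0$. In particular, Theorem~\ref{main} is sharp for all $d\ge1$ and all $t$.
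\item If the inequality in (2) fails, choose $a\le\lceil\frac{d+s}2\rceil$ and $b\le\lceil\frac{d+t}2\rceil$ with $a+b=d+c$. Both are at most $d$, hence at least $c$. Then $\dim\IPD(M)\le s$, $\dim\IPD(N)\le t$, and $\eta_c(M,N)\ne0$.
\item Each example satisfies the support conditions of (3), with $\dim(M)+\dim(N)=d+c$.
\end{itemize}

\subsection{The hypotheses on supports}
We use the localization sequence to produce modules of finite projective dimension, as Levine \cite{Le} and Roberts--Srinivas \cite{RS} do.

\begin{prop}\label{curve}
Let $m,r\ge1$, and set
$$A=k[[x_1,\dots,x_m,y_1,\dots,y_m,z_1,\dots,z_r]]/\Bigl(\sum x_iy_i\Bigr),\qquad N=A/(x).$$
There is a finitely generated $A$-module $M$ with $\dim(M)=1$, $\IPD(M)=\{\m\}$, and $\theta(M,N)\ne0$.
\end{prop}

\begin{proof}
The singular locus of $A$ is $V(x,y)$. Let $U$ be the punctured spectrum. The function $\theta(-,N)$ is additive on modules of finite projective dimension on $U$, and it vanishes on modules of finite length. So it defines a homomorphism $K_0(U)\to\Z$.

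Let $V=A/(y,z)$. Its support meets $V(x,y)$ only in $\m$, and $\theta(V,N)=1$ by Hochster's formula. Let $\fp=(x,y,z_2,\dots,z_r)$, a closed point of $U$. The module $V'=A/(y,z_2,\dots,z_r)$ has finite projective dimension on $U\setminus\{\fp\}$. The exact sequence
$$0\to V'\xrightarrow{z_1}V'\to V\to0$$
shows that $[V]=0$ in $K_0(U\setminus\{\fp\})$.

By localization and excision (\cite{TT} Section 7), the class $[V]\in K_0(U)$ comes from $K_0^{\{\fp\}}(\Spec A_\fp)$. As $A_\fp$ is Cohen--Macaulay, this group is generated by modules of finite length and finite projective dimension (\cite{RS} Proposition 2). Each such module is $M_\fp$ for a finitely generated $A$-module $M$ with support $V(\fp)$. Thus $[V]$ is an integer combination of the classes of such modules $M$, and one of them has $\theta(M,N)\ne0$.
\end{proof}

Here $d=2m+r-1$, $\dim(N)=m+r$, and $\dim\IPD(N)\le r$. For $m\ge2$ we have $\dim(M)\le\frac{d-r}2$ and $\dim(M)+\dim(N)\le d$. So the hypotheses on supports cannot be dropped from Theorem~\ref{main}, or from parts (1) and (3) of Theorem~\ref{ci}.

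\section{Proof of Theorem~\ref{verbatim}}\label{last}

Over a field, a standard argument with Frobenius weights improves \eqref{depth} by one degree for algebraic classes.

\begin{lem}\label{border}
Let $P$ be a regular local ring containing a field in which $\ell\ne0$, and let $B=P/(g)$ be a hypersurface of dimension $2m>0$, with closed point $x$. Assume $\Spec(B)$ is as in Section~\ref{etale}. Then the image in $\cK^{\{x\}}(\Spec B)$ of a perfect complex supported at $x$ has no component of weight $m$.
\end{lem}

\begin{proof}
By Popescu's theorem \cite{Po}, $P$ is a filtered colimit of smooth algebras over its prime field $\F$. Descend $g$, the complex, and a regular system of parameters $x_1,\dots,x_{2m+1}$ to one such algebra $P_0$. Let $V=\Spec P_0/(g)$ and $D=V(x_1,\dots,x_{2m+1})$. We may arrange that $D\subseteq V$ and that the complex is acyclic on $V\setminus D$.

The $x_i$ are linearly independent in the cotangent space of $P_0$ at the image of $x$. After shrinking around that point, $V$ is a hypersurface of pure dimension $e$, and $D$ is smooth of dimension $e-2m$. Our class is pulled back from $\cK^D(V)$, so it suffices to show that $H^{2m}_D(V,\Z_\ell(m))\otimes\Q=0$.

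By \eqref{depth} and the Hochschild--Serre spectral sequence, this group consists of the Galois invariants of $H^{2m}_{D}(V_{\overline\F},\Q_\ell(m))$. If $\F=\Q$, generic base change (\cite{De}, Th.\ finitude) embeds these invariants in the corresponding invariants for the reduction of $(V,D)$ modulo a large prime. So we may assume that $\F$ is finite and, treating components separately, that $D$ is connected.

A nonzero class is then a nonzero morphism
$$\Q_{\ell,D}(-m)[e-2m]\to\Q_{\ell,V}[e].$$
Both objects are perverse, the target by Theorem~\ref{gabber}. In the sense of \cite{BBD}, the source is simple and pure of weight $e$, and the target is mixed of weights $\le e$. So the source embeds in the weight $e$ quotient of the target. That quotient is semisimple over $\overline\F$ (\cite{BBD} 5.3.5 and 5.3.8). Hence, over $\overline\F$, there is a nonzero morphism $\Q_{\ell,V}[e]\to\Q_{\ell,D}[e-2m]$. But these morphisms form the group $H^{-2m}(D_{\overline\F},\Q_\ell)=0$.
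\end{proof}

\begin{proof}[Proof of Theorem~\ref{verbatim}]
Suppose (b) fails. Apply Proposition~\ref{curve} with $r=1$ if $d$ is even and $r=2$ if $d$ is odd. This gives a counterexample to (a) with $\dim(M)=1$. If $\sigma=0$, then (a) follows from Theorem~\ref{main}.

It remains to treat $\sigma=1$ and $n=d+1=2m$. Pass to the strict henselization, and use the notation of the proof of Theorem~\ref{ci}, with $c=1$. We have $s,t\le1$. By \eqref{sum} and \eqref{ij},
$$\theta(M,N)=\langle\alpha_m,\beta_m\rangle.$$
By Proposition~\ref{factor}, it suffices to show that $\gamma_Y(\alpha)$ has no component of weight $m$.

Let $\Sigma$ be the union of $\{\m\}$ and the singular locus of $Q/(f)$. Then $X\setminus\Sigma$ is regular. Since $\dim(M)\le m-1$, the support of $M[v]$ has codimension at least $m+1$ in $X$. On a regular scheme, the class of a sheaf supported in codimension $\ge q$ lies in the sum of the $p^j$-eigenspaces of $K_0\otimes\Q$ with $j\ge q$ (\cite{GS} Proposition 5.3). So, with $h(y)=\prod_{j=m+1}^{n+1}(y-p^j)$, the class $h(\psi)\kappa_Y(\alpha)$ restricts to zero in $K_0(X\setminus\Sigma)_\Q$.

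The set $\Sigma\setminus Y$ consists of finitely many closed points $x$ of $X\setminus Y$. Each $\cO_{X,x}$ is a hypersurface of dimension $2m$. We may take $Q$ to contain a field, since the given complete ring does. By localization and excision, $h(\psi)\kappa_Y(\alpha)$ comes from $\bigoplus_xK_0^{\{x\}}(\Spec\cO_{X,x})_\Q$. Lemma~\ref{border} shows that $h(\psi)\gamma_Y(\alpha)$ has no component of weight $m$. Since $h(p^m)\ne0$, neither does $\gamma_Y(\alpha)$.
\end{proof}

\end{document}
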